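\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\ffi}{\varphi}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Absence of Anderson Localisation in the Critical Chalker--Coddington Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Chalker--Coddington model with independent uniform phases at its self-dual point. On a torus of side $\ell$ we prove that, with high probability, every normalised eigenfunction has modulus at least $\exp(-C\log^2\ell)$ on every link. In the plane, almost surely, no eigenfunction has a tail smaller than $\exp(-C\log^2R)$ beyond distance $R$. For each other value of the tunnelling amplitude, either the same bounds hold or the model is exponentially dynamically localised.
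\end{abstract}

\section{Introduction}

The Chalker--Coddington model is a random unitary operator on the edges of the square lattice. Call a node of $\bZ^2$ even or odd according to the sum of its coordinates. Orient the horizontal edges from odd to even nodes and the vertical edges from even to odd nodes. The oriented edges are called links and form a set $\mathcal L$. Each node has two incoming and two outgoing links.

Fix $0<t<1$. Let $U_0$ be the unitary on $\ell^2(\mathcal L)$ which, at each node, maps the incoming to the outgoing links by a unitary $2\times2$ matrix. The entries of this matrix have modulus $t$ for a left turn and $\sqrt{1-t^2}$ for a right turn. The model is
\[
U=DU_0,\qquad D=\operatorname{diag}(\omega_e)_{e\in\mathcal L},
\]
where the $\omega_e$ are independent and uniform on $\bS^1$. Labelling the links by their midpoints gives the operator on $\ell^2(\bZ^2)$ of \cite{ABJ1,ABJ2,ABJ3}. The same definition applies on the torus $(\bZ/\ell\bZ)^2$ for even $\ell$.

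The model was introduced in \cite{CC} to describe the transition between two quantum Hall plateaux. One expects Anderson localisation except at the self-dual value $t=1/\sqrt2$. There the eigenfunctions should spread over the whole sample, with amplitudes which are powers of its size \cite{KOK,EM}.

Asch, Bourget and Joye proved localisation on cylinders \cite{ABJ1}, and dynamical localisation in the plane for $t$ near $0$ or $1$ \cite{ABJ2}. In \cite{ABJ3} they showed that an integer-valued flow forces absolutely continuous spectrum along an interface between the two phases; see \cite{BY} for recent work on edge spectrum. In the bulk, a jump of the Hall conductance is known to force dynamical delocalisation in Landau Hamiltonians \cite{GKS} and in Chern insulators \cite{PRR}. These bulk results concern disorder averages or uniform localisation bounds. They do not bound individual eigenfunctions from below.

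An index cannot give such a bound on its own. Suppose that each node chooses $t=0$ or $t=1$ by a fair coin. This variant has all the symmetries of the self-dual model. Its trajectories are the hulls of critical bond percolation, so it conducts on every scale with probability bounded below. Yet all hulls are finite \cite{Ha}, and there is a basis of finitely supported eigenfunctions.

We show that the quantum model behaves differently. At $t=1/\sqrt2$, on the torus of side $\ell$, with probability tending to one, \emph{all} normalised eigenfunctions satisfy
\[
|\ffi(x)|\ge e^{-C\log^2\ell}\qquad\text{on \emph{all} links }x.
\]
In the plane, almost surely, every eigenfunction has mass at least $e^{-C\log^2R}$ outside the ball of radius $R$, for all large $R$. In particular none decays exponentially, or like a stretched exponential. For general $t$ we prove an alternative between these bounds and exponential dynamical localisation. The precise statements are in Section \ref{sec:index}.

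The proof treats $-\log|G(x,y)|$, where $G$ is the Green function, as a random distance. Interference makes it a metric up to errors of order $\log\ell$. The flow of \cite{Ki,ABJ3}, measured along an absorbing boundary, produces on every scale paths whose diameter in this metric is of order $\log\ell$. We then let a ball of the metric grow by absorbing such paths. The difficulty is that the ball depends on all the phases. Reimer's inequality \cite{Re} allows us nevertheless to use the paths of an independent sample at each step. After $O(\log\ell)$ steps the ball covers the torus. The count of steps is the one familiar from critical first passage percolation \cite{CCD}.

Our results stop short of the full conjecture. We do not obtain a power law, we do not exclude eigenvalues in the plane, and we do not show that $1/\sqrt2$ is the only value without localisation. The recent proof of pure point spectrum for the planar Anderson model \cite{OAI} uses symmetric scattering matrices, which are not available here.

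\section{Properties of the model}

We collect the symmetries of the model and the dependence of its Green function on one phase and on the spectral parameter. Constants $c,C>0$ depend only on $t$ unless stated otherwise. Distances between links are distances between midpoints. Two links are \emph{adjacent} if they share a node, and connectedness refers to this relation.

For a set $W$ of links, $P_W$ is the coordinate projection, $\|\ffi\|_W=\|P_W\ffi\|$, $U_W=P_WUP_W$, and
\[
G_W(x,y;z)=\langle\delta_x,(1-zU_W)^{-1}\delta_y\rangle,\qquad x,y\in W.
\]
We omit $W$ for the whole plane or torus. For $|z|<1$ we may let the phases range over the closed unit disc. Then $G$ is holomorphic in the phases, $\|G\|\le(1-|z|)^{-1}$, and setting the phases outside $W$ to zero turns $G(x,y;z)$ into $G_W(x,y;z)$.

For a rectangle $Q$ of nodes, let $W(Q)$ be the set of links with an endpoint in $Q$, and write $G_Q=G_{W(Q)}$. The links entering $Q$ form $\partial^-Q$, and those leaving it form $\partial^+Q$.

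Let $\Sigma$ be the group generated by the translations by even vectors and the quarter turns about centres of faces. It acts transitively on the links.

\begin{lem}\label{lem:sym}
i) For $\zeta\in\bS^1$, $\zeta U$ has the law of $U$. Hence, for finite $W$, $1-U_W$ is almost surely invertible.

ii) The joint law of the moduli $|G_W(x,y;z)|$ is invariant under $\Sigma$. If $t=1/\sqrt2$, it is also invariant under $(x_1,x_2)\mapsto(-x_1,x_2)$.

iii) Let $|z|=1$, let $\xi$ be supported in $\partial^-Q$, and let $\chi=\xi+zU_{W(Q)}\chi$. Then $\|\chi\|_{\partial^+Q}=\|\xi\|$. If a phase is replaced by zero, this holds with $\le$. In particular the matrix
\[
S^Q=\big(G_Q(x,y;1)\big)_{x\in\partial^+Q,\ y\in\partial^-Q}
\]
is unitary.
\end{lem}

\begin{proof}
i) The phases are uniform, and $\det(1-\zeta U_W)$ has finitely many zeros.

ii) These maps preserve the orientation of the links and the moduli of the entries of $U_0$. Two unitary $2\times2$ matrices with the same moduli differ by diagonal unitaries on both sides. So the image of $U_0$ is $D_1U_0D_2$, with $D_1,D_2$ diagonal. Now $DD_1U_0D_2=D_2^{-1}(D_2DD_1U_0)D_2$, and $D_2DD_1$ has the law of $D$.

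iii) The operator $U_{W(Q)}$ annihilates the links of $\partial^+Q$ and is isometric on the others. Its range is orthogonal to $\xi$. Hence $\|\chi\|^2=\|\xi\|^2+\|\chi\|^2-\|\chi\|^2_{\partial^+Q}$. A zero phase turns this into an inequality. Finally, $\partial^+Q$ and $\partial^-Q$ have the same size.
\end{proof}

Let $U^y$ be $U$ with $\omega_y=0$, and put $\psi^y(z)=(1-zU^y)^{-1}\delta_y$. Let $\mu_y$ be the spectral measure of $U^*$ in $\delta_y$. The next lemma contains the unitary forms of the a priori bound of \cite{AM} and of spectral averaging \cite{SW}.

\begin{lem}\label{lem:one}
Let $|z|<1$, and let the phases lie in the closed unit disc.

i) $G\delta_y=\psi^y/(1-k_y\omega_y)$, where $k_y$ does not depend on $\omega_y$ and
\begin{equation}\label{eq:ward}
(1-|z|^2)\|\psi^y\|^2\le1-|k_y|^2 .
\end{equation}
Equality holds if the other phases lie in $\bS^1$. In particular $|G(y,y;z)|\ge1/2$.

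ii) The average of $|G(x,y;z)|^{1/2}$ over $\omega_x,\omega_y\in\bS^1$ is at most $C$.

iii) If the other phases lie in $\bS^1$, the average of $\mu_y$ over $\omega_y$ is normalised Lebesgue measure.
\end{lem}

\begin{proof}
i) Put $k_y=z(U_0\psi^y)(y)$. Then $(1-zU)\psi^y=(1-k_y\omega_y)\delta_y$ and $\psi^y(y)=1$. Taking norms in $\psi^y=\delta_y+zU^y\psi^y$ gives \eqref{eq:ward}.

ii) Let $x\ne y$, and let $\chi$ be $\psi^y$ with $\omega_x=0$. The same norm computation shows that $b=z(U_0\chi)(x)$ has $|b|\le1$. By i) applied to $U^y$, we have $\psi^y(x)=\omega_xb/(1-k'\omega_x)$, where $|k'|<1$ and $k'$ depends on neither $\omega_x$ nor $\omega_y$. Thus
\[
|G(x,y;z)|\le|1-k_y\omega_y|^{-1}|1-k'\omega_x|^{-1}.
\]
Integrate the square root over $\omega_y$ and then over $\omega_x$. For $x=y$ only the first factor occurs.

iii) By i), the average of $G(y,y;z)=\int(1-z\bar\zeta)^{-1}d\mu_y(\zeta)$ equals $1$ for all $|z|<1$.
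\end{proof}

A polynomially weak damping changes the Green function only by a bounded \emph{factor}, however small its entries are.

\begin{lem}\label{lem:damp}
Let $W$ have at most $N$ links and let $0<\eta<1$. With probability at least $1-CN^4\eta$, for all $x,y\in W$,
\[
\tfrac12|G_W(x,y;1)|\le|G_W(x,y;1-\eta)|\le2|G_W(x,y;1)|.
\]
Consequently
\begin{equation}\label{eq:wegner}
\bP\big(\max_{x,y}|G_W(x,y;1)|>s\big)\le CN^4/s .
\end{equation}
\end{lem}

\begin{proof}
By Cramer's rule, the entries which do not vanish identically are quotients of polynomials in $z$ of degree at most $N$. These polynomials have at most $N^3+N$ zeros in total. Outside a set of measure $CN^4\eta$, a point $\zeta\in\bS^1$ is at distance at least $10N\eta$ from all of them. Passing from $\zeta$ to $(1-\eta)\zeta$ then changes the modulus of each linear factor by a ratio in $[1-\frac1{10N},1+\frac1{10N}]$. Each entry has at most $2N$ such factors. Lemma \ref{lem:sym} i) reduces to $\zeta=1$. For \eqref{eq:wegner} take $\eta=2/s$.
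\end{proof}

\subsection{The Green function as a distance}\label{sec:dist}

On the torus of side $\ell$ we fix a parameter $\kappa\ge100$ and write
\[
N=2\ell^2,\qquad M=N^\kappa,\qquad\rho=1-1/M,\qquad G(x,y)=G(x,y;\rho).
\]
Thus $N$ is the number of links, and $\|G\|\le M$ for every choice of phases. We always assume that $\ell$ is large.

\begin{prop}\label{prop:metric}
There is an event $\Omega$ with $\bP(\Omega^c)\le CN^4/M$ on which
\begin{align}
|G(x,e)|\,|G(e,y)|&\le M^2|G(x,y)|&&\text{for all }x,e,y,\label{eq:tri}\\
|G(x,y)|&\le4|G(y,x)|&&\text{for all }x,y,\label{eq:rec}\\
|G(x,y)|&\ge M^{-8}&&\text{for adjacent }x,y.\label{eq:adj}
\end{align}
\end{prop}

\begin{proof}
Inequality \eqref{eq:tri} is clear for $e=y$. Let $e\ne y$ and fix all phases except $\omega=\omega_e$. The dependence of $U$ on $\omega$ has rank one, so $G(x,y)=(A+B\omega)/(1-k_e\omega)$. The resolvent identity gives $\omega\partial_\omega G(x,y)=G(x,e)G(e,y)$. Unless both sides of \eqref{eq:tri} vanish identically,
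\[
\frac{G(x,e)G(e,y)}{G(x,y)}=\frac{B\omega}{A+B\omega}+\big(G(e,e)-1\big).
\]
The last term has modulus at most $M$. The first exceeds $M$ in modulus only if $\omega$ is within $1/M$ of $-A/B$. Summing over $x,e,y$, we find that \eqref{eq:tri} fails with probability at most $N^3/M$.

Since $U$ is unitary, $(1-U)^{-1}+(1-U^*)^{-1}=1$. Hence $|G(x,y;1)|=|G(y,x;1)|$, and Lemma \ref{lem:damp} gives \eqref{eq:rec}.

For \eqref{eq:adj}, let $S$ be the $2\times2$ block of $U$ at a node. No entry of $S$ vanishes. So for $\xi\ne0$, at most one of the four components of $\xi$ and $S\xi$ is zero. The same holds for $S^T\chi$ and $\chi$ when $\chi\neq0$. By compactness,
\begin{equation}\label{eq:unc}
\max_e|\xi_e(S^T\chi)_e|+\max_f|(S\xi)_f\chi_f|\ge c\|\xi\|\|\chi\|,
\end{equation}
where $e$ runs over the incoming and $f$ over the outgoing links.

Let $y$ be incoming and $x$ outgoing. Take $\xi_e=G(e,y)$ and $\chi_f=G(x,f)$. Both vectors have norm at least $1/2$. Also $\rho(S\xi)_f=G(f,y)$ and $\rho(S^T\chi)_e=G(x,e)$. So \eqref{eq:unc} and \eqref{eq:tri} give $|G(x,y)|\ge cM^{-2}$. By \eqref{eq:rec}, both $|G(x,y)|$ and $|G(y,x)|$ are at least $M^{-3}$. One more use of \eqref{eq:tri} covers two incoming or two outgoing links.
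\end{proof}

\begin{rem}
Inequality \eqref{eq:unc} is false for $t\in\{0,1\}$. This is where the argument distinguishes the model from percolation.
\end{rem}

\section{Index and delocalisation}\label{sec:index}

\begin{definition}
For an integer $r\ge1$, let $p(r)$ be the maximum of
\[
\bP\big(\exists\,x,y\in W(Q):\ |x-y|\ge r,\ |G_Q(x,y;1)|\ge r^{-100}\big)
\]
over rectangles $Q$ with sides at most $100r$. We call $t$ \emph{conducting} if $\liminf_{r\to\infty}p(r)>0$.
\end{definition}

This asks only that, with probability bounded below, some pair of distant links be weakly coupled. Our main result upgrades it to all pairs and all eigenfunctions.

\begin{thm}\label{thm:main}
The value $t=1/\sqrt2$ is conducting. For every conducting $t$ the following hold.
\begin{enumerate}
\item For each $n$ there is $C_n$ such that, on the torus of large even side $\ell$, with probability at least $1-\ell^{-n}$,
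\[
\min_{x,y}|G(x,y;1)|\ge e^{-C_n\log^2\ell}
\qquad\text{and}\qquad
\min_x|\ffi(x)|\ge e^{-C_n\log^2\ell}
\]
for every normalised eigenfunction $\ffi$ of $U$.
\item In the plane, almost surely, every eigenfunction $\ffi$ of $U$ satisfies
\[
\sum_{|x|\ge R}|\ffi(x)|^2\ge e^{-C\log^2R}\qquad\text{for all }R\ge R_0(\ffi).
\]
\item In the plane, almost surely, every non-zero $\chi\in\ell^2(\mathcal L)$ satisfies
\[
\lim_{T\to\infty}\frac1T\sum_{n=0}^{T-1}\sum_xe^{C\log^2(1+|x|)}\,|(U^n\chi)(x)|^2=\infty .
\]
\end{enumerate}
\end{thm}

The remaining values of $t$ are localised in the strong sense.

\begin{thm}\label{thm:loc}
If $t$ is not conducting, then in the plane $U$ has almost surely an orthonormal basis of eigenfunctions, and its eigenprojections $P_j$ satisfy
\[
\bE\sup_{n\in\bZ}|U^n(x,y)|\le\bE\sum_j|P_j(x,y)|\le Ce^{-c|x-y|}.
\]
\end{thm}

Together they exclude intermediate rates of decay.

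\begin{cor}
Suppose that, with positive probability, $U$ has an eigenfunction in the plane with $\log|\ffi(x)|/\log^2|x|\to-\infty$. Then $t\ne1/\sqrt2$, and the conclusion of Theorem \ref{thm:loc} holds.
\end{cor}

We prove the first sentence of Theorem \ref{thm:main} now, the rest of it in Section \ref{sec:growth}, and Theorem \ref{thm:loc} in Section \ref{sec:loc}. The quantity $F$ below is the flow of \cite{Ki,ABJ3}. Its near integrality is a finite-dimensional version of the integrality of the index of a pair of projections \cite{ASS}.

\begin{prop}\label{prop:selfdual}
If $t=1/\sqrt2$, then $p(r)\ge1/7$ for large $r$.
\end{prop}

\begin{proof}
Consider the rectangles
\[
Q_0=[-10r,10r]\times[0,20r],\quad Q_1=Q_0+(30r,0),\quad Q_2=[-10r,40r]\times[0,20r].
\]
Call $Q_i$ \emph{local} if $|S^{Q_i}_{xy}|<r^{-100}$ whenever $|x-y|\ge r$. This fails with probability at most $p=p(r)$.

Label the boundary links along the bottom side by their abscissa. The even ones leave the rectangle and the odd ones enter it. For an integer $m$ at distance at least $9r$ from the lower corners, set
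\[
F_i(m)=\sum_{|x-y|<r}\big(\one_{x\ge m}-\one_{y\ge m}\big)|S^{Q_i}_{xy}|^2,
\]
where $x,y$ run over the bottom links. We write $\approx$ for equality up to $O(r^{-50})$.

\emph{Conservation.} If $Q_i$ is local, unitarity gives
\begin{equation}\label{eq:cons}
F_i(m)-F_i(m+1)=\sum_{|x-y|<r}(\one_{x=m}-\one_{y=m})|S^{Q_i}_{xy}|^2=(-1)^m+O(r^{-199}).
\end{equation}

\emph{Integrality.} Let $Q_i$ be local and write $S=S^{Q_i}$. Let $\Pi$ project on the outgoing bottom links in $[m,m+8r]$. Let $J$ project on the incoming bottom links in $[m-4r,m+4r]$. The projection $P=S^*\Pi S$ satisfies
\[
\tr JPJ\approx F_i(m)+\#\{y\text{ odd}:m\le y\le m+4r\}.
\]
Take an incoming link $y$ in the range of $J$ and another, $y'$, outside it. We claim that $\langle S\delta_{y'},\Pi S\delta_y\rangle\approx0$. If $y\le m-r$, then $\Pi S\delta_y\approx0$. If $y\ge m+r$, then $\Pi S\delta_y\approx S\delta_y$, which is orthogonal to $S\delta_{y'}$. Otherwise $|y-y'|>3r$, and the two vectors are concentrated on disjoint sets.

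The eigenvalues $\nu\in[0,1]$ of $JPJ$ therefore satisfy
\[
\sum\nu(1-\nu)=\|(1-J)PJ\|^2_{HS}\approx0 .
\]
Hence $F_i(m)$ is an integer up to $O(r^{-50})$.

\emph{Locality.} Let $Q_0$ be local and let $y$ be an incoming bottom link with label in $[-r,r]$. At $z=1$,
\[
G_{Q_2}\delta_y-G_{Q_0}\delta_y=G_{Q_2}P_{W(Q_2)\setminus W(Q_0)}UG_{Q_0}\delta_y .
\]
Only the links leaving $Q_0$ through its right side contribute. So this vector has norm $O(r^{-99}\|G_{Q_2}\|)$. By \eqref{eq:wegner}, $\|G_{Q_2}\|\le r^{12}$ with probability $1-o(1)$. In that case $F_2(0)\approx F_0(0)$. Likewise $F_2(30r)\approx F_1(30r)$ if $Q_1$ is local.

\emph{Conclusion.} The events $\{F_0(0)>1/2\}$ and $\{F_1(30r)>1/2\}$ are independent and have the same probability $q$. By \eqref{eq:cons}, $F_2(0)\approx F_2(30r)$ when $Q_2$ is local. So the two events coincide outside a set of probability $3p+o(1)$, and
\[
2q(1-q)\le3p+o(1).
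\]
By the reflection symmetry, $-F_0(1)$ has the law of $F_0(0)$. If $Q_0$ is local, \eqref{eq:cons} and integrality show that exactly one of $F_0(0)>1/2$ and $F_0(1)<-1/2$ holds. Thus $|2q-1|\le p$. We obtain $(1-p^2)/2\le3p+o(1)$, which forces $p\ge1/7$.
\end{proof}

\subsection{Channels}

From here to the end of Section \ref{sec:growth}, $t$ is conducting. We use the notation of Section \ref{sec:dist}; the constants in the next three lemmas do not depend on $\kappa$.

A \emph{path} is a nearest neighbour path, regardless of the orientation of its links. An \emph{$r$-arm} is a path stopped when it first reaches distance at least $r$ from its starting point. Its displacement has length between $r$ and $r+1$.

\begin{definition}
A path is a \emph{channel} if $|G(x,y)|\ge M^{-13}$ for all pairs $x,y$ of its links.
\end{definition}

By Lemma \ref{lem:sym}, the law of the set of channels is invariant under $\Sigma$.

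\begin{lem}\label{lem:channel}
There are $r_0$ and $p_0>0$ such that the following holds for $r_0\le r\le\ell/2000$. With probability at least $p_0$, some $r$-arm starting within distance $200r$ of the origin is a channel.
\end{lem}

\begin{proof}
Put $r'=\lceil r\rceil+1$. Take a rectangle $Q$ which realises $p(r')$, and place it in the torus next to the origin. By Lemma \ref{lem:damp}, with probability at least $p(r')-CN^4/M$, there are $x,y\in W(Q)$ with $|x-y|\ge r'$ and $|G_Q(x,y;\rho)|\ge1/M$. Choose such a pair as a function of the phases in $W(Q)$.

The function $\log|G(x,y)|$ is plurisubharmonic in the other phases. Its mean over them is therefore at least $\log|G_Q(x,y;\rho)|\ge-\log M$. Also $|G(x,y)|\le M$. By Markov's inequality, $|G(x,y)|\ge M^{-3}$ with conditional probability at least $1/2$. Assume this and $\Omega$; the total probability is bounded below.

Let $\psi=G\delta_y$. Let $\gamma$ be the component of $y$ in $\{|\psi|>M^{-5}\}$, and let $E$ be the complement of $\gamma$. A link of $E$ adjacent to $\gamma$ has $|\psi|\le M^{-5}$. For any other link of $E$, both links leading into it lie in $E$. Since $\psi=\rho U\psi$ on $E$,
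\[
\|\psi\|_E^2\le NM^{-10}+\rho^2\|\psi\|_E^2 .
\]
So $\|\psi\|_E^2\le NM^{-9}<M^{-6}$, and $x\in\gamma$. Hence $\gamma$ contains an $r$-arm starting at an endpoint of $y$. For $e,f\in\gamma$, \eqref{eq:tri} and \eqref{eq:rec} give
\[
|G(e,f)|\ge M^{-2}|G(e,y)||G(y,f)|\ge M^{-13}.\qedhere
\]
\end{proof}

We know nothing about the shape of a channel. The next lemma is a substitute for crossing estimates. We write $u\wedge v$ for the determinant of two planar vectors, and say that two paths \emph{meet} if they share a node.

\begin{lem}\label{lem:area}
Let $\alpha,\beta$ be paths in $\bZ^2$ with displacements $u,v$. There are at least $|u\wedge v|/2$ even vectors $w$ for which $\beta+w$ meets $\alpha$.
\end{lem}

\begin{proof}
Assume $u\wedge v\ne0$ and parametrise the paths as polygonal curves. The map $(\sigma,\tau)\mapsto\alpha(\sigma)-\beta(\tau)$ induces a map from a two-torus to $\bR^2/(\bZ u+\bZ v)$. It sends generators of the fundamental group to generators, so it has degree $\pm1$ and is onto. Hence the planar image has area at least $|u\wedge v|$.

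This image is a union of segments and of unit lattice squares. The corners of the squares are differences of a node of $\alpha$ and a node of $\beta$. Each square has two even corners, and each point is a corner of four squares.
\end{proof}

An \emph{$s$-cross} is a pair of $s$-arms whose displacements satisfy $|u\wedge u'|\ge s^2/2$. Fix $s_0=\max(r_0,10)$.

\begin{lem}\label{lem:hit}
There is $c_0>0$ such that the following holds for $s_0\le s\le10^{-5}\ell$.

i) Let $\alpha$ be a fixed $s$-arm. With probability at least $c_0$, some $50s$-arm is a channel whose initial $s$-arm meets $\alpha$ and forms an $s$-cross with it.

ii) Fix a direction, and an $s$-cross contained in a ball of radius $4s$. With probability at least $c_0$, some $50s$-arm is a channel whose initial $s$-arm meets the cross and whose total displacement is within an angle $\pi/4$ of that direction.
\end{lem}

\begin{proof}
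Call a $50s$-arm \emph{suitable} if it has the required geometric properties. Let $\beta$ be any $50s$-arm starting within distance $10^4s$ of the origin. We first show that at least $s^2/16$ elements of $\Sigma$ map $\beta$ to a suitable arm. Write $v$ for the displacement of the initial $s$-arm.

In case i), let $u$ be the displacement of $\alpha$, and $v^\perp$ the quarter turn of $v$. Since $(u\wedge v)^2+(u\wedge v^\perp)^2=|u|^2|v|^2$, we can rotate $\beta$ so that $|u\wedge v|\ge s^2/2$.

In case ii), rotate $\beta$ so that its total displacement has the required direction. Let $u,u'$ be the displacements of the arms of the cross. The identity
\[
(u\wedge u')v=(v\wedge u')u+(u\wedge v)u'
\]
gives $\max(|u\wedge v|,|u'\wedge v|)\ge s^2/8$.

In both cases Lemma \ref{lem:area} provides the translations.

All symmetries obtained in this way send the origin into a fixed ball of radius $Cs$. They therefore lie in a set $\Sigma_0\subset\Sigma$ of size at most $Cs^2$ which does not depend on $\beta$. By invariance and Lemma \ref{lem:channel},
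\begin{align*}
\bP(\text{some channel is suitable})
&=\frac1{|\Sigma_0|}\,\bE\,\#\{\sigma\in\Sigma_0:\sigma\beta\text{ is suitable for some channel }\beta\}\\
&\ge\frac{p_0s^2}{16|\Sigma_0|}.\qedhere
\end{align*}
\end{proof}

\section{Growth of level sets}\label{sec:growth}

Fix a link $o$ incident to the origin. A \emph{cluster} is a connected set of links containing $o$. Let $d$ be the largest number of the form $2^is_0$ with $d\le10^{-5}\ell$. Fix a target node $b$ with $|b|\le d$. We first show that a cluster can be led to $b$ by attaching $O(\log\ell)$ channels.

\begin{lem}\label{lem:stages}
There are $m\le C\log\ell$ and families of clusters $\cA_1,\dots,\cA_m$, each closed under enlargement, with the following properties.
\begin{enumerate}
\item $\cA_1$ consists of the clusters which reach distance $s_0$ from the origin.
\item Every cluster in $\cA_m$ has a node within distance $100s_0$ of $b$.
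\item Let $g\in\cA_i$ be a fixed cluster, $i<m$. With probability at least $c_0$, there is a channel $\beta$ which shares a node with $g$ and satisfies $g\cup\beta\in\cA_{i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal R_s$ consist of the clusters which reach distance $s$ from the origin. Put $\sigma_k=(9/10)^kd/100$, and let $k_*$ be the first $k$ with $\sigma_k<s_0$. Let $\mathcal P_k$ consist of the $g\in\mathcal R_d$ with a node $a$ such that $|a-b|\le100\sigma_k$. Let $\mathcal T_k$ consist of those which also contain a $\sigma_k$-cross within distance $4\sigma_k$ of such a node $a$. The sequence is
\[
\mathcal R_{s_0},\ \mathcal R_{2s_0},\ \dots,\ \mathcal R_d=\mathcal P_0,\ \mathcal T_0,\ \mathcal P_1,\ \mathcal T_1,\ \dots,\ \mathcal P_{k_*}.
\]
Only property 3 needs a proof.

\emph{From $\mathcal R_s$ to $\mathcal R_{2s}$.} The cluster contains an $s$-arm starting at the origin. The channel given by Lemma \ref{lem:hit} i) starts within distance $2(s+1)$ of the origin. It therefore ends beyond distance $2s$.

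\emph{From $\mathcal P_k$ to $\mathcal T_k$.} Put $s=\sigma_k$. The cluster has diameter at least $d\ge100s$, so it contains an $s$-arm starting at $a$. Lemma \ref{lem:hit} i) completes this arm to a cross within distance $3(s+1)\le4s$ of $a$.

\emph{From $\mathcal T_k$ to $\mathcal P_{k+1}$.} Put $s=\sigma_k$. If $|a-b|\le90s$, any channel given by Lemma \ref{lem:hit} ii) will do. Otherwise apply that lemma with the direction of $b-a$. The channel starts within distance $6s$ of $a$, and its displacement $w$ has $50s\le|w|\le51s$. Since $90s<|a-b|\le100s$,
\[
|a+w-b|^2\le|a-b|^2+|w|^2-\sqrt2\,|a-b|\,|w|\le(74s)^2 .
\]
So the channel ends within distance $80s\le100\sigma_{k+1}$ of $b$.
\end{proof}

We shall apply this to level sets of $G(\cdot,o)$, which are far from independent of the channels. The following inequality replaces independence. For Borel sets $A,B\subset(\bS^1)^N$, let $A\,\square\,B$ be the set of $\omega$ for which there is a set $K$ of coordinates with two properties:
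\begin{itemize}
\item every configuration which agrees with $\omega$ on $K$ lies in $A$;
\item every configuration which agrees with $\omega$ outside $K$ lies in $B$.
\end{itemize}

\begin{thm}[van den Berg--Kesten--Reimer]\label{thm:reimer}
The set $A\,\square\,B$ is Lebesgue measurable, and $\bP(A\,\square\,B)\le\bP(A)\bP(B)$.
\end{thm}

This was conjectured in \cite{BK}, proved for finite product spaces in \cite{Re}, and extended to Lebesgue measure in \cite{AGH}. The events need not be monotone.

\begin{prop}\label{prop:green}
For each $n$ there are $\kappa$ and $C_n$ such that, for large $\ell$,
\[
\bP\Big(\min_{x,y}|G(x,y)|\ge e^{-C_n\log^2\ell}\Big)\ge1-\ell^{-n}.
\]
The same holds for every larger $\kappa$, with another $C_n$.
\end{prop}

\begin{proof}
Let $\psi=G\delta_o$. On $\Omega$, \eqref{eq:tri} and \eqref{eq:adj} give
\begin{equation}\label{eq:harnack}
|\psi(e')|\ge M^{-10}|\psi(e)|\qquad\text{for adjacent }e,e'.
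\end{equation}

\emph{Step 1: the levels.} For $j\ge1$ choose a deterministic $\lambda_j\in[M^{-30j},2M^{-30j}]$ such that
\begin{equation}\label{eq:margin}
\big|\,|\psi(e)|-\lambda_j\big|>\lambda_j/M\qquad\text{for all }e
\end{equation}
holds with probability at least $1-4N/M$. Such a value exists, because this bound holds on average over the interval. Let $\Omega_j$ be the intersection of $\Omega$ with the event \eqref{eq:margin}.

Let $\gamma_j$ be the component of $o$ in $\{|\psi|>\lambda_j\}$. Since $|\psi(o)|\ge1/2$, these sets form an increasing sequence of clusters. For a cluster $g$, let $I(g)$ be the largest $i$ with $g\in\cA_i$, or $0$ if there is none. By \eqref{eq:harnack}, there is a constant $j_0$ such that $I(\gamma_j)\ge1$ on $\Omega$ for $j\ge j_0$.

\emph{Step 2: one step of growth.} Let $g$ be a cluster with $1\le I(g)<m$. We claim that
\begin{equation}\label{eq:step}
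\bP\big(\gamma_j=g,\ I(\gamma_{j+1})=I(g),\ \Omega_j\big)\le(1-c_0)\,\bP(\gamma_j=g).
\end{equation}
Let $A=\{\gamma_j=g\}$. Let $B$ be the event that no channel $\beta$ sharing a node with $g$ has $g\cup\beta\in\cA_{I(g)+1}$. By Lemma \ref{lem:stages}, $\bP(B)\le1-c_0$. By Theorem \ref{thm:reimer}, it suffices to show that every $\omega$ in the event on the left of \eqref{eq:step} belongs to $A\,\square\,B$. We take
\[
K=\{e:|\psi(e)|>M^{-11}\lambda_j\}.
\]
By \eqref{eq:harnack}, $K$ contains $g$ and all links adjacent to it. Primes will refer to a second configuration $\omega'$, which need not lie in $\Omega$.

Suppose first that $\omega'=\omega$ on $K$. The resolvent identity reads
\[
\psi'-\psi=G'(D'D^{-1}-1)(\psi-\delta_o).
\]
The diagonal factor vanishes on $K$, which contains $o$. So
\[
\|\psi'-\psi\|\le2M\|\psi\|_{K^c}\le2\sqrt N\,M^{-10}\lambda_j<\lambda_j/M .
\]
By \eqref{eq:margin} the set $\{|\psi|>\lambda_j\}$ is unchanged, and $\omega'\in A$.

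Suppose next that $\omega'=\omega$ outside $K$. Now we use $G'-G=\rho\,G(D'-D)U_0G'$. For $y\in K$ and any $x$, it gives
\[
|G'(x,y)|\le|G(x,y)|+2M\|G(x,\cdot)\|_K\le M^2\max_{e\in K}|G(x,e)| .
\]
Let $\beta$ be a channel for $\omega'$ which shares a node with $g$. It has a link $y\in K$. For each link $x$ of $\beta$ we have $|G'(x,y)|\ge M^{-13}$, so some $e\in K$ has $|G(x,e)|\ge M^{-15}$. Inequality \eqref{eq:tri}, for the original $\omega$, then gives
\[
|\psi(x)|\ge M^{-2}|G(x,e)|\,|\psi(e)|\ge M^{-28}\lambda_j>\lambda_{j+1}.
\]
Thus $g\cup\beta\subset\gamma_{j+1}(\omega)$. Since $I(\gamma_{j+1}(\omega))=I(g)$, the cluster $g\cup\beta$ is not in $\cA_{I(g)+1}$. So $\omega'\in B$, and \eqref{eq:step} is proved.

\emph{Step 3: iteration.} Put $Z_j=2^{-I(\gamma_j)}$ if $I(\gamma_j)<m$, and $Z_j=0$ otherwise. Then
\[
Z_{j+1}\le\tfrac12Z_j+\tfrac12Z_j\one_{I(\gamma_{j+1})=I(\gamma_j)}.
\]
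Summing \eqref{eq:step} over $g$ with the weights $2^{-I(g)}$, we obtain
\[
\bE Z_{j+1}\le(1-c_0/2)\,\bE Z_j+CN^4/M,\qquad j\ge j_0 .
\]
Consequently
\[
\bP\big(I(\gamma_J)<m\big)\le2^m\,\bE Z_J\le2^m\Big((1-c_0/2)^{J-j_0}+CN^{4-\kappa}\Big).
\]
Here $2^m\le\ell^C$, and no constant depends on $\kappa$. Take $\kappa$ large and $J$ a large multiple of $\log\ell$. Then $\Omega$ holds and $I(\gamma_J)=m$, except with probability $\ell^{-n-5}$. In that case Lemma \ref{lem:stages} and \eqref{eq:harnack} give
\[
|G(x,o)|\ge M^{-30J-C}
\]
for the links $x$ incident to $b$.

By Lemma \ref{lem:sym} and a union bound, this estimate holds simultaneously for all pairs of links at distance at most $d/2$, with probability at least $1-N^2\ell^{-n-5}$. Any two links of the torus are joined by a bounded number of such pairs. We conclude with \eqref{eq:tri}, since $J\log M=O(\log^2\ell)$.
\end{proof}

\subsection{Eigenfunctions}

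\begin{proof}[Proof of Theorem \ref{thm:main}]
1. The bound on $G(x,y;1)$ follows from Proposition \ref{prop:green} and Lemma \ref{lem:damp}. That lemma also gives $|G(y,y;1)|\le2M$. Almost surely $\psi^y(x;1)=G(x,y;1)/G(y,y;1)$. So there is $\lambda=e^{-C_n\log^2\ell}$ such that
\[
\bP\big(|\psi^y(x;1)|<\lambda\big)\le\ell^{-n-7}\qquad\text{for all }x,y.
\]
Let $E_{xy}$ be the set of $\zeta\in\bS^1$ for which $1-\zeta U^y$ is not invertible or $|\psi^y(x;\zeta)|<\lambda$. It does not depend on $\omega_y$. By Lemma \ref{lem:one} iii) and rotation invariance,
\[
\bE\,\mu_y(E_{xy})=\bE|E_{xy}|=\bP(1\in E_{xy})\le\ell^{-n-7}.
\]
Hence, with probability at least $1-N^3\ell^{-n-7}$, we have $\mu_y(E_{xy})<1/N$ for all $x,y$.

Assume this, and let $\ffi=\zeta U\ffi$ with $\|\ffi\|=1$. Choose $y$ with $|\ffi(y)|^2\ge1/N$. Then $\mu_y(\{\zeta\})\ge1/N$, so $\zeta\notin E_{xy}$ for every $x$. The equation $\ffi=\ffi(y)\delta_y+\zeta U^y\ffi$ gives $\ffi=\ffi(y)\psi^y(\zeta)$. Thus $|\ffi(x)|\ge\lambda/\sqrt N$ for all $x$.

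2. Fix a link $y$. For a large integer $R$, let $Q=[-R,R]^2$, $W=W(Q)$ and
\[
\mathcal E_R(\zeta)=\big\|(1-\zeta U^y_W)^{-1}\delta_y\big\|_{\partial^+Q}.
\]
To estimate this quantity, embed $Q$ in the torus of side $4R$. For a link $x\notin W$, the identity $G\delta_y=G_Q\delta_y+\rho\,GP_{W^c}UG_Q\delta_y$ gives
\[
|G(x,y)|\le M\,\|G_Q(\cdot,y;\rho)\|_{\partial^+Q}.
\]
Moreover $\mathcal E_R(1)=\|G_Q(\cdot,y;1)\|_{\partial^+Q}/|G_Q(y,y;1)|$. Proposition \ref{prop:green}, and Lemma \ref{lem:damp} for $W$, show that
\[
\bP\big(\mathcal E_R(1)<e^{-C\log^2R}\big)\le R^{-2},
\]
with $C$ independent of $y$. The same holds at every $\zeta\in\bS^1$.

By the Borel--Cantelli lemma and Fubini's theorem, almost surely there is a Lebesgue null set of $\zeta$ outside which $\mathcal E_R(\zeta)$ is defined and at least $e^{-C\log^2R}$ for all large $R$. This null set does not depend on $\omega_y$. By Lemma \ref{lem:one} iii), it is almost surely null for the planar measure $\mu_y$. Assume this for every $y$.

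Let $\ffi=\zeta U\ffi$ be an eigenfunction, and choose $y$ with $\ffi(y)\ne0$. Then $\zeta$ is an atom of $\mu_y$, so it avoids the null set. On $W$,
\[
\ffi=(1-\zeta U_W^y)^{-1}\big(\ffi(y)\delta_y+P_{\partial^-Q}\ffi\big).
\]
By Lemma \ref{lem:sym} iii),
\[
|\ffi(y)|\,\mathcal E_R(\zeta)\le\|\ffi\|_{\partial^+Q}+\|\ffi\|_{\partial^-Q}.
\]
All these boundary links have $|x|\ge R$. The claim follows after increasing $C$.

3. Let $w(x)=e^{2C\log^2(1+|x|)}$, with $C$ from part 2. Then $\sum_xw(x)|\ffi(x)|^2=\infty$ for every eigenfunction. Let $P_j$ be the eigenprojections. By Wiener's theorem, the time average of $|(U^n\chi)(x)|^2$ tends to $\sum_j|(P_j\chi)(x)|^2$. If some $P_j\chi\ne0$, the claim follows from Fatou's lemma. Otherwise the averaged mass leaves every finite set, and the claim follows because $w(x)\to\infty$.
\end{proof}

\section{The non-conducting case}\label{sec:loc}

The proof of Theorem \ref{thm:loc} uses established methods: a first multiscale step as in \cite{GK}, a finite volume criterion as in \cite{ASFH}, and a second moment bound as in \cite{Gr,HJS}. We include it because our starting hypothesis is weaker than that of \cite{ABJ2}.

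For an even node $v$, let $Q(v,R)=v+[-R,R]^2$. Call $Q=Q(v,R)$ \emph{good} if
\[
\sum_{e\in\partial^-Q}|G_Q(x,e;1)|\le R^{-90}\qquad\text{whenever }|x-v|_\infty\le R/2,
\]
and \emph{bad} otherwise. Let $q(R)$ be the probability that it is bad. For large $r$ we have $q(2r)\le p(r)$.

\begin{lem}\label{lem:msa}
For large $R$, $q(100R)\le Cq(R)^2+CR^{-22}$.
\end{lem}

\begin{proof}
Distances in this proof are in the maximum norm. Let $Q'=Q(0,100R)$. Consider the squares $Q(v,R)\subset Q'$ with centres in the grid $2\lfloor R/4\rfloor\bZ^2$. Their number is bounded, and every link is within $R/4$ of a grid point.

Squares whose centres are more than $2R+1$ apart are independent. So, except with probability $Cq(R)^2$, all bad centres are within $2R+1$ of one of them, say $v_*$. By \eqref{eq:wegner}, except with probability $CR^{-22}$, the Green functions of $Q'$ and of all the $Q(v,3R)$ have entries at most $R^{30}$. Assume both properties.

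Let $\ffi=G_{Q'}(\cdot,e';1)$ with $e'\in\partial^-Q'$. For a square $Q\subset Q'$ and $x\in W(Q)$,
\begin{equation}\label{eq:poisson}
\ffi(x)=\sum_{e\in\partial^-Q}G_Q(x,e;1)\ffi(e).
\end{equation}
We claim that every link $x$ with $|x|_\infty\le90R$ has a link $x'$ within distance $8R$ such that $|\ffi(x)|\le R^{-50}|\ffi(x')|$. If the square at the nearest grid point is good, this follows from \eqref{eq:poisson}. Otherwise apply \eqref{eq:poisson} to $Q(v_*,3R)$. This costs a factor $CR^{31}$ and leads to a link whose nearest grid point is more than $2R+1$ from $v_*$. The square there is good, and one more step proves the claim.

If $|x|_\infty\le50R$, we can apply the claim five times. This gives $|\ffi(x)|\le R^{-220}$, so $Q'$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
By assumption $\liminf q(R)=0$. Iterating Lemma \ref{lem:msa} from a large scale at which $q$ is small gives $q(R)\le CR^{-20}$ along a sequence $R\to\infty$.

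Take such an $R$, and let $Q=Q(v,R)$, where $v$ is the even endpoint of $x$. By Lemma \ref{lem:one} ii), Fatou's lemma and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:box}
\bE|G_Q(x,e;\rho)|^{1/4}\le CR^{-10},\qquad e\in\partial^-Q,
\end{equation}
holds at $\rho=1$. By uniform integrability it also holds for all $\rho<1$ close enough to $1$. We now work in the plane, at such a $\rho$.

Let $y\in V=W(Q)^c$ and put $h=\rho\,U_0G_V\delta_y$. Two applications of the resolvent identity give
\[
G(x,y)=\sum_{e,f\in\partial^-Q}G_Q(x,e)\,G(e,f)\,\omega_f\,h(f).
\]
The factors $G_Q(x,e)$ and $h(f)$ are independent, and neither depends on $\omega_e$ or $\omega_f$. We remove $G(e,f)$ by averaging over these two phases. Next, $|G(f,y)|=\rho|(U_0G\delta_y)(f)|$, and $h(f)$ is the value of $\rho(U_0G\delta_y)(f)$ when the phases in $W(Q)$ vanish. So $\bE|h(f)|^{1/4}\le\bE|G(f,y)|^{1/4}$ by subharmonicity. With \eqref{eq:box},
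\[
\bE|G(x,y)|^{1/4}\le CR^{-8}\max_{f\in\partial^-Q}\bE|G(f,y)|^{1/4}.
\]
Fix $R$ with $CR^{-8}\le1/2$ and iterate. We obtain $\bE|G(x,y;\rho)|^{1/4}\le Ce^{-c|x-y|}$, uniformly as $\rho\to1$.

By Lemma \ref{lem:one} i), the average of $(1-\rho^2)|G(x,y;\rho)|^2$ over $\omega_y$ equals
\[
\frac{|\psi^y(x)|^2}{\|\psi^y\|^2}\le\min\big(1,|\psi^y(x)|^2\big)\le\big(2|G(x,y;\rho)|\big)^{1/4}.
\]
Rotation invariance and Parseval's identity then give
\[
(1-\rho^2)\sum_{n\ge0}\rho^{2n}\,\bE|U^n(x,y)|^2\le Ce^{-c|x-y|}.
\]
By Wiener's theorem the left side tends to $\bE\sum_j|P_j(x,y)|^2$ as $\rho\to1$. Its sum over $x$ equals $1$. Dominated convergence gives $\bE\sum_j\|P_j\delta_y\|^2=1$, so the spectrum is almost surely pure point. Finally, $P_j=P_j^2$ and the Cauchy--Schwarz inequality give
\[
\bE\sum_j|P_j(x,y)|\le\sum_e\Big(\bE\sum_j|P_j(x,e)|^2\Big)^{1/2}\Big(\bE\sum_j|P_j(e,y)|^2\Big)^{1/2}\le Ce^{-c|x-y|}.\qedhere
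\]
\end{proof}

\end{document}
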